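\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theo}{Theorem}
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}[pro]{Lemma}
\newtheorem{defi}[pro]{Definition}
\numberwithin{equation}{section}
\def\ep{\varepsilon}
\def\om{\Omega}
\def\he{h_{\rm ex}}
\def\nab{\nabla}
\def\np{\nabla^\perp}
\def\curl{\operatorname{curl}}
\def\dv{\operatorname{div}}
\def\dist{\operatorname{dist}}
\def\hal{\tfrac12}
\def\D{\mathcal D}
\def\R{\mathcal R}
\def\T{\mathbb T}
\def\mc{\mathbb C}
\def\1{\mathbf 1}
\def\la{\langle}
\def\ra{\rangle}
\def\tr{\triangle}

\title{Exact Crystallization of Vortices in the Ginzburg-Landau Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the triangular Abrikosov lattice is the exact ground state of the two-dimensional Ginzburg-Landau energy when the mean magnetic field lies between a fixed constant and a small fixed fraction of the second critical field. On every flat torus, whatever the number of vortices, the energy per vortex is at least that of the triangular lattice solution, and only that solution gives equality. No limit is taken in the parameters.

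We also strengthen the theorem of Sandier and Serfaty on minimizers in a bounded sample. The sample need not be convex, the applied field may be a small fixed fraction of $H_{c_2}$, and the blown-up currents converge to those of triangular lattices.

The proofs take as an input the recent theorem on the universal optimality of the triangular lattice for pair interactions.
\end{abstract}

\noindent{\bf keywords:} Ginzburg-Landau, Abrikosov lattice, crystallization, renormalized energy.

\section{Introduction}

Sandier and Serfaty \cite{SS} showed that the vortices of Ginzburg-Landau minimizers are governed, as the cores shrink to points, by a Coulombian renormalized energy. Our purpose is to determine the minimizers themselves, for cores of small but fixed size. Sections \ref{sW} and \ref{sGL} introduce the two energies, and Section \ref{sold} reviews what is known. The results are stated in Sections \ref{sper} and \ref{sdom}.

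\subsection{The renormalized energy}\label{sW}

We identify the plane with $\mc$ and set
$$\Lambda=\mathbb Z+e^{i\pi/3}\mathbb Z,\qquad m=4\pi/\sqrt3,$$
so that $\Lambda$ has density $m/2\pi$. A \emph{copy} of a set or a field is its image under an orientation preserving isometry. We write $\np=(-\partial_2,\partial_1)$. We fix a smooth radial cutoff $0\le\zeta\le1$, equal to $1$ on $B_{1/2}$ and supported in $B_1$.

A random object is \emph{stationary} if its law is translation invariant. Periodic objects are made stationary by a uniform random shift. The expected average of a stationary function or measure $F$ is denoted by $\la F\ra$. Divergences of integrable stationary fields have mean zero, so we may integrate by parts in $\la\cdot\ra$.

By a \emph{point configuration} we mean a stationary set $X$ whose mutual distances are bounded below by a positive constant, and such that $\#(X\cap B_R)/|B_R|\to m/2\pi$ almost surely. We let $\nu=2\pi\sum_{a\in X}\delta_a$. The mean per point of a translation covariant quantity $F(a)$ is $[F]=\la F\nu\ra/m$.

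Let $\sigma\ge0$ and let $(w,k)$ be a stationary pair such that
\begin{equation}\label{adm}
\curl w+\sigma k=\nu-m,\qquad \la k^2\ra<\infty .
\end{equation}
We assume that $w$ is uniformly bounded once $\np\log|x-a|$ is subtracted near each $a\in X$. We set
$$W_\sigma(w,k)=\lim_{r\to0}\Big(\hal\la|w|^2\1_{\{\dist(\cdot,X)>r\}}\ra+\frac m2\log r\Big)+\frac\sigma2\la k^2\ra .$$
For $\sigma=0$ this is the energy of \cite{SS} in stationary form, and for $\sigma>0$ it is the London energy. Let $H_\Lambda$ be the periodic solution with mean zero of $(-\Delta+\sigma)H_\Lambda=2\pi\sum_{a\in\Lambda}\delta_a-m$. We put $W_\sigma^\tr=W_\sigma(-\np H_\Lambda,H_\Lambda)$.

We use the Gaussian case of the universal optimality theorem \cite{O1,O2}.

\medskip\noindent{\bf (UO)} \emph{If $X\subset\mc$ is locally finite and $\#(X\cap B_R)/|B_R|\to m/2\pi$, then for all $\alpha>0$}
$$\liminf_{R\to\infty}\frac1{\#(X\cap B_R)}\sum_{a\ne b\in X\cap B_R}e^{-\alpha|a-b|^2}\ \ge\sum_{\gamma\in\Lambda\setminus\{0\}}e^{-\alpha|\gamma|^2}.$$

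\noindent These references are computer-assisted preprints, distributed with a Lean formalization of the statement. We have not checked their proofs. Both of our theorems rely on (UO), which enters only through Proposition \ref{london}.

\subsection{The Ginzburg-Landau energy}\label{sGL}

For a smooth, bounded, simply connected domain $\om$, let
$$G_\ep(u,A)=\frac12\int_\om|\nab_Au|^2+|\curl A-\he|^2+\frac{(1-|u|^2)^2}{2\ep^2},\qquad\nab_A=\nab-iA .$$
The current is $j(u,A)=(iu,\nab_Au)$, with $(\cdot,\cdot)$ the real scalar product of $\mc$. Vortices are present between the critical fields $H_{c_1}\sim\lambda_\om|\log\ep|$ and $H_{c_2}=\ep^{-2}$. Here $1/\lambda_\om=2(1-\min h_0)$, where $-\Delta h_0+h_0=0$ in $\om$ and $h_0=1$ on $\partial\om$.

In the periodic problem, $\om$ is replaced by a flat torus, $u$ is a section of a Hermitian line bundle of degree $N\ge1$, and $A$ is a unitary connection. The mean $\bar h$ of $\curl A$ is then prescribed, and up to an additive constant we may take $\he=\bar h$. In the unit of length $\ell=\sqrt{m/\bar h}$, the field $B=\curl A$ has mean $m$ and the energy density is
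\begin{equation}\label{e}
e(u,A)=\frac12|\nab_Au|^2+\frac{(B-m)^2}{2\sigma}+\frac{(1-|u|^2)^2}{4\xi^2},\qquad \xi^2=\frac{\ep^2\bar h}m,\quad\sigma=\frac m{\bar h}.
\end{equation}
We also allow $\sigma=0$. This means that $B=m$ is imposed and the middle term is dropped.

\subsection{Earlier works}\label{sold}

The prediction that minimizers are triangular vortex lattices goes back to \cite{Ab,KRA}. Lattice solutions have been constructed in various regimes, see for instance \cite{ST}. The difficulty is to compare them with all other configurations.

For convex $\om$ and $\he\ll\ep^{-2}$, Theorems 4 and 5 of \cite{SS} give the minimal energy up to $o(1)$ per vortex. They also show that almost every blow-up limit minimizes the renormalized energy. The conjecture made there, that $\Lambda$ is a minimizer of that energy, follows from (UO) by Petrache and Serfaty \cite{PS}, and a direct proof is given in \cite{O3}. Faulhuber and Petersen \cite{FP} study equality in (UO). Muratov and Simon \cite{MS} announce uniqueness and rigidity estimates for logarithmic point charges on tori.

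For $\he=b\ep^{-2}$, the bulk energy was characterized in \cite{SS3} as a thermodynamic limit. The lowest Landau level problem, which describes the limit $b\to1$, has recently been treated by Di Fratta and Slastikov \cite{DS} and by Cheng \cite{Ch}.

These crystallization results all concern limiting models. To our knowledge, none applies to \eqref{e} with $\xi>0$ fixed.

\subsection{Main result in the periodic case}\label{sper}

\begin{theo}\label{th1}
For every $\sigma_0>0$ there is $\xi_0>0$ such that the following hold for $0<\xi\le\xi_0$ and $0\le\sigma\le\sigma_0$.
\begin{enumerate}
\item On $\mc/\Lambda$, the energy \eqref{e} has a unique minimizer up to gauge and translation. It has one zero, of degree one, and is invariant up to gauge under the rotation by $\pi/3$ about that zero. We call it the \emph{Abrikosov solution}, and denote its mean energy density by $e_\tr=e_\tr(\xi,\sigma)$.
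\item Let $\T$ be any flat torus with $m|\T|=2\pi N$, where $N\ge1$ is an integer. Every configuration of degree $N$ satisfies
$$\int_\T e(u,A)\ge e_\tr|\T| .$$
Equality holds if and only if its lift to the plane is gauge equivalent to a copy of the Abrikosov solution.
\end{enumerate}
\end{theo}

In the original units, the range is $\delta\le\bar h\le c(\delta)\ep^{-2}$ for any $\delta>0$. The essential point is that $\xi_0$ depends neither on $N$ nor on the shape of $\T$.

\subsection{Main result in bounded domains}\label{sdom}

We recall some notation from \cite{SS}. Let $\ep'=\ep\sqrt{\he}$. Let $h_N$ minimize $\|h-\he\|_{H^1}$ over $\he+H^1_0(\om)$ under the constraint $\int_\om|-\Delta h+h|=2\pi N$. Then
$$-\Delta h_N+h_N=\bar h_N\1_{\omega_N},\qquad \bar h_N=\min h_N,\quad\omega_N=\{h_N=\bar h_N\}.$$
We set $G^N_\ep=\pi N|\log\ep'|+\hal\|h_N-\he\|_{H^1}^2$. Let $N_0$ be the real number for which $\bar h_{N_0}=\he-\hal|\log\ep'|$, and let $\ell=(m/\bar h_{N_0})^{1/2}$.

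Let $u_0=f(r)e^{i\theta}$ be the radial vortex of degree one. The constant of \cite{BBH} is
$$\gamma_0=\lim_{R\to\infty}\Big(\int_{B_R}\hal|\nab u_0|^2+\tfrac14(1-f^2)^2-\pi\log R\Big).$$
Let $b_0=m\xi_0^2$, where $\xi_0$ corresponds to $\sigma_0=1$. For $0<b\le b_0$, let $j_b$ be the current of the Abrikosov solution with $\xi=\sqrt{b/m}$ and $\sigma=0$. Let $j_0=-\np H_\Lambda$, again with $\sigma=0$.

\begin{theo}\label{th2}
Let $\om$ be smooth, bounded and simply connected. Assume that, as $\ep\to0$,
$$\he/|\log\ep|\to\lambda\in(\lambda_\om,+\infty],\qquad\ep^2\he\to b\in[0,b_0].$$
Let $(u_\ep,A_\ep)$ minimize $G_\ep$. Given $1<p<2$, let $P_\ep$ be the law in $L^p_{\rm loc}$ of $\ell\,j(u_\ep,A_\ep)(x+\ell\,\cdot)$, where $x$ is uniformly distributed in $\omega_{N_0}$.
\begin{enumerate}
\item Every sequence $\ep\to0$ has a subsequence along which $P_\ep$ converges. Every limit is translation invariant and concentrated on the copies of $j_b$.
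\item If $b=0$ then, with $m_\lambda=1-1/(2\lambda)$,
$$\min G_\ep=\min_{N\in\{\lfloor N_0\rfloor,\lceil N_0\rceil\}}G_\ep^N+N_0\Big(\frac{2\pi}mW_0^\tr+\frac\pi2\log\frac m{m_\lambda}+\gamma_0+o(1)\Big).$$
\item If $b>0$ then $\min G_\ep=m^{-1}\he|\om|\big(e_\tr(\sqrt{b/m},0)+o(1)\big)$.
\end{enumerate}
The same holds for $\lambda=\lambda_\om$, provided $\he-\lambda_\om|\log\ep|\gg\log|\log\ep|$ and the minimum of $h_0$ is unique and nondegenerate.
\end{theo}

The last condition on $h_0$ holds in convex domains, so all the regimes of \cite{SS} are included. For convex $\om$ and $b=0$, item 2 already follows from \cite{SS,O3}, and item 1 is close to the statements on tori in \cite{MS}. What is new is Theorem \ref{th1}, the range $b>0$, and the removal of convexity.

We do not prove Abrikosov's prediction in full. The range $b_0<b<1$, moderate values of $\ep$, and the dilute limit $\bar h\to0$ at fixed $\ep$ are not covered. The constant $\xi_0$ comes from compactness arguments and is not explicit.

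\subsection{Method and plan of the paper}

An expansion with an error of $o(1)$ per vortex cannot exclude rare defects. We need an error which is small compared to the mean defect $\D$ of the vortex configuration. In Section \ref{s2} we deduce from (UO) that $W_\sigma-W_\sigma^\tr$ controls $\D$. In Section \ref{s3} we show that all the vortices of a minimizer have degree one and are uniformly separated.

We then place a rotated piece of the Abrikosov solution on each vortex, and expand the energy around the resulting field. Since this field solves the equations exactly near the vortices, the core energy never has to be computed. The expansion is carried out in Section \ref{s4}, and Theorem \ref{th1} is proved in Section \ref{s5}. Section \ref{s6} contains the proof of Theorem \ref{th2}.

\part{Point configurations}

\section{Stability of the triangular lattice}\label{s2}

The use of Voronoi cells, and of the area as a null Lagrangian, follows \cite{FT,Th}; see also \cite{O3,MS}. For $\sigma=0$ on tori, an estimate of the same kind as Proposition \ref{london} is announced in \cite{MS}, with a different proof.

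In this section, $X$ is a point configuration and constants do not depend on its separation. Stationarity gives the mass transport identity $[\sum_bF(a,b)]=[\sum_bF(b,a)]$, which we use freely.

\subsection{The mean defect}

Let $V_a$ be the Voronoi cell of $a\in X$, so that $[|V_a|]=\sqrt3/2$. Suppose that $B(a,3/2)$ contains exactly six other points of $X$, called the neighbors of $a$. Write their squared distances to $a$ as $1+y_k$, and the angles between consecutive neighbors as $\pi/3+\theta_k$. We call $a$ \emph{regular} if in addition $|y|^2+|\theta|^2\le\delta_0^2$. The small constant $\delta_0$ is chosen in Lemma \ref{gauss}. We set
$$D(a)=\begin{cases}|y|^2+|\theta|^2&\text{if $a$ is regular,}\\1+|V_a|&\text{otherwise,}\end{cases}\qquad\qquad\D=[D].$$
At a regular point, $|V_a|$ is a smooth function of $(y,\theta)$. For $y=0$ it equals $\frac14\sum_k\tan(\frac\pi6+\frac{\theta_k}2)$. Since $\sum\theta_k=0$ and the tangent is strictly convex, Taylor's formula gives
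\begin{equation}\label{area}
c|\theta|^2-C|y|^2\le|V_a|-\frac{\sqrt3}2-\frac1{4\sqrt3}\sum_ky_k\le CD(a),
\end{equation}
with $c,C$ independent of small $\delta_0$.

For $L\ge3$ let $D_L(a)=\sum_{b\in X\cap B(a,10L)}D(b)$. We say that $a$ is \emph{$L$-good} if $D_L(a)\le c_0L^{-4}$, where $c_0$ is a small constant. All the points of $X\cap B(a,10L)$ are then regular. A regular point is at distance at least $9/10$ from all the others. Mass transport and Markov's inequality therefore give
\begin{equation}\label{bad}
[\1_{\text{not $L$-good}}]+[\1_{\text{$L$-good}}D_L]\le CL^6\D .
\end{equation}

Let $a$ be $L$-good and let $\mathbf e=(a,a')$ be an edge to one of its neighbors. Following lattice paths from neighbor to neighbor defines a \emph{chart} $\gamma\mapsto x_\gamma\in X$ on $\Lambda\cap B_{4L}$, with $x_0=a$ and $x_1=a'$. Along a path of $k$ steps, directions drift by $O(kD_L^{1/2})$. So in coordinates where $x_0=0$ and $x_1>0$,
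\begin{equation}\label{chart}
|x_\gamma-\gamma|\le CL^2D_L(a)^{1/2}\le1/100 .
\end{equation}
Because regular points are isolated, \eqref{chart} shows that $x_\gamma$ does not depend on the path. It also shows that the chart covers $X\cap B(a,3L)$.

\begin{lem}\label{null}
Let $\mathcal F$ be a function of $(x_\gamma)_{\gamma\in\Lambda\cap B_{2L}}$ which is invariant under orientation preserving isometries. Assume that $\mathcal F$ and its partial derivatives of order at most two are bounded by $M$ on $\{\max|x_\gamma-\gamma|\le1/100\}$. If $F(a)=\mathcal F((x_\gamma))$ in every chart at every $L$-good point, then
$$\big|[F\1_{\text{$L$-good}}]-\mathcal F(\Lambda)\big|\le CL^CM\D .$$
\end{lem}

\begin{proof}
For an edge $\mathbf e$, let $y(\mathbf e)$ be its squared length minus one. For a directed edge $\mathbf f$ of $\Lambda\cap B_{3L}$, let $\mathbf f(\mathbf e)$ be its image in the chart defined by $\mathbf e$. Each $x_\gamma$ is obtained by solving a chain of $O(L)$ nearly equilateral triangles from their side lengths. Hence
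$$F(a)=\mathcal F(\Lambda)+\sum_{\mathbf f}c_{\mathbf f}\,y(\mathbf f(\mathbf e))+O(L^CMD_L(a)),\qquad\sum_{\mathbf f}|c_{\mathbf f}|\le CL^CM,$$
with coefficients independent of $\mathbf e$. We average this over the edges issuing from good points.

For fixed $\mathbf f$, the map $\mathbf e\mapsto\mathbf f(\mathbf e)$ is injective, since a path can be retraced. By mass transport and \eqref{bad}, its image contains all the edges issuing from regular points, except for $O(L^6\D)$ of them per point. Thus
$$\Big[\1_{\text{$L$-good}}\sum_{\mathbf e}y(\mathbf f(\mathbf e))\Big]=\Big[\1_{\rm regular}\sum_ky_k\Big]+O(L^6\D).$$
The first term on the right is $O(\D)$, by \eqref{area} and $[|V_a|]=\sqrt3/2$. The remaining errors are controlled by \eqref{bad}.
\end{proof}

\subsection{Steep Gaussians}

\begin{lem}\label{gauss}
There is $\alpha_0$ such that, for $\alpha\ge\alpha_0$ and $U(r)=e^{-\alpha(r^2-1)}$,
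$$\Big[\sum_{b\ne a}U(|a-b|)\Big]\ge\sum_{\gamma\in\Lambda\setminus\{0\}}U(|\gamma|)+\D .$$
\end{lem}

\begin{proof}
With a smooth partition of unity, write $U=\sum_{k\ge0}U_k$, where $U_k\ge0$. We take $U_0$ equal to $U$ on $[0,\frac65]$ and supported in $[0,\frac75]$. For $k\ge1$ we take $U_k$ supported in $[k+\frac15,k+\frac75]$, so that $\|U_k\|_{C^2}\le Ce^{-\alpha k^2/4}$.

For $k\ge1$ we discard the points which are not $(k+2)$-good and apply Lemma \ref{null}. For large $\alpha$, these terms together contribute at least their lattice value minus $\D$. It is thus enough to prove $[\beta]\ge c\alpha\D$, where
$$\beta(a)=\sum_{b\ne a}U_0(|a-b|)-6+4\sqrt3\,\alpha\Big(|V_a|-\frac{\sqrt3}2\Big).$$
If $a$ is regular, \eqref{area} gives
$$\beta(a)\ge\sum_k(e^{-\alpha y_k}-1+\alpha y_k)+\alpha(c|\theta|^2-C|y|^2).$$
The sum is at least $c\alpha|y|^2\min(\alpha,1/\delta_0)$. We fix $\delta_0$ small and obtain $\beta(a)\ge c\alpha D(a)$ for large $\alpha$.

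Call a point \emph{tight} if another point lies at distance less than $1-\tau$ from it. We claim that, for a small $\tau>0$, an irregular point $a$ with no tight point in $B(a,7)$ satisfies $|V_a|\ge\sqrt3/2+\tau$. Otherwise take counterexamples with $\tau\to0$. Their cells lie in $B(a,3)$ by convexity. They converge to a Voronoi cell of area at most $\sqrt3/2$ in a packing of discs of unit diameter. Such a cell is the circumscribed regular hexagon \cite{FT}. All centers other than $a$ and its six neighbors are then at distance at least $\sqrt3$ from $a$. So $a$ is eventually regular, which proves the claim. For these irregular points too, $\beta(a)\ge c\alpha D(a)$.

Finally, every point satisfies
$$\beta(a)\ge c\alpha D(a)-C\alpha+e^{\alpha\tau}\1_{\rm tight}(a).$$
Points which are not tight are $(1-\tau)$-separated. Hence the proportion of points within distance $7$ of a tight point is at most $C[\1_{\rm tight}]$. For large $\alpha$, the last term compensates the loss $C\alpha$ at these points.
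\end{proof}

\subsection{Application to the renormalized energy}

Let $\Phi$ be a stationary function, bounded in $C^1$ once $\log|x-a|$ is added near each $a\in X$. Assume that $g=\nu-m-(-\Delta+\sigma)\Phi$ is bounded. Expanding the squares and using \eqref{adm}, we find
\begin{equation}\label{dual}
W_\sigma(w,k)=W_\sigma(-\np\Phi,\Phi)+\la\Phi g\ra+\hal\la|w+\np\Phi|^2+\sigma(k-\Phi)^2\ra .
\end{equation}

\begin{pro}\label{london}
For $0\le\sigma\le\sigma_0$ we have $W_\sigma(w,k)\ge W_\sigma^\tr+c\D$, where $c>0$ depends only on $\sigma_0$.
\end{pro}

\begin{proof}
As in \cite{PS}, we use the heat kernel $p_\tau$. Take
$$\Phi=\int_0^Te^{-\sigma\tau}p_\tau*(\nu-m)\,d\tau,\qquad\text{so that}\qquad g=e^{-\sigma T}p_T*(\nu-m).$$
Then $\la\Phi\ra=0$, and $\la\Phi g\ra\ge0$ by the semigroup property. Let $\Phi^{\rm reg}(a)$ be the value at $a$ of $\Phi+\log|\cdot-a|$. Integration by parts gives $W_\sigma(-\np\Phi,\Phi)=\frac m2[\Phi^{\rm reg}]-\hal\la\Phi g\ra$. So by \eqref{dual},
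$$W_\sigma(w,k)\ge\frac m2[\Phi^{\rm reg}]=c_{T,\sigma}+\pi m\int_0^Te^{-\sigma\tau}\Big[\sum_{b\ne a}p_\tau(a-b)\Big]d\tau,$$
where $c_{T,\sigma}$ does not depend on $X$. For $X=\Lambda$, the right-hand side tends to $W_\sigma^\tr$ as $T\to\infty$. By (UO) and Fatou's lemma, the integrand is at least its lattice value for every $\tau$. By Lemma \ref{gauss}, it exceeds that value by at least $c\D$ when $\alpha_0\le1/(4\tau)\le2\alpha_0$.
\end{proof}

\part{From point configurations to Ginzburg-Landau}

In Sections \ref{s3}--\ref{s5}, $\xi$ is small and $0\le\sigma\le\sigma_0$. Constants may depend on $\sigma_0$. The symbol $o(1)$ refers to $\xi\to0$, and is uniform in $\sigma$, in the torus and in the ground states considered.

\section{A priori bounds}\label{s3}

\begin{defi}\label{gs}
A \emph{ground state} is a pair $(u,A)$ on the plane of one of the following two types.
\begin{enumerate}
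\item[(i)] It is the lift of a minimizer of \eqref{e} on a torus whose diameter is at most the length of its shortest period.
\item[(ii)] We have $\sigma=0$, $B=m$ and $|u|\le1$, and $u$ minimizes $\int e(\cdot,A)$ among its compactly supported perturbations.
\end{enumerate}
\end{defi}

Minimizers on tori exist, are smooth in a suitable gauge, and satisfy $|u|\le1$. For a ground state we set $\rho=|u|$, $j=(iu,\nab_Au)$, $v=j/\rho^2$ and $X=\{u=0\}$. The Euler-Lagrange equations provide a function $H$ such that
\begin{equation}\label{EL}
-\nab_A^2u=\xi^{-2}u(1-\rho^2),\qquad j=-\np H,\qquad B=m+\sigma H .
\end{equation}
In case (i), $H$ is periodic with mean zero. (If $\sigma=0$, constant variations of $A$ show that $j$ has mean zero, and we normalize $H$.) Outside $X$ we have
\begin{equation}\label{EL2}
\dv(\rho^{-2}\nab H)=B,\qquad-\xi^2\Delta(1-\rho)+\rho(1+\rho)(1-\rho)=\xi^2\rho^{-3}|\nab H|^2 .
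\end{equation}

\subsection{Insertion of a dipole}

The next lemma replaces Lieb's observation that each point of a minimizing Coulomb configuration minimizes the potential of the others (see \cite{RS}). It is important that the logarithm has coefficient exactly one.

\begin{lem}\label{osc}
Ground states satisfy $|\nab_Au|\le C/\xi$, $|B|\le C|\log\xi|$, and
\begin{equation}\label{eosc}
|H(x)-H(y)|\le\log\Big(1+\frac{\min(|x-y|,\sigma^{-1/2})}\xi\Big)+C .
\end{equation}
If $\sigma\le\xi$, then $B=m+o(1)$ uniformly.
\end{lem}

\begin{proof}
Let $\delta=\min(\xi,\|B\|_\infty^{-1/2})$. Interior estimates in the Coulomb gauge on discs of radius $\delta$ give $|\nab H|\le|\nab_Au|\le C/\delta$.

We use the substitution of Lassoued and Mironescu \cite{LM}. If $\psi-1$ and $\alpha$ have compact support, \eqref{EL} shows that replacing $(u,A)$ by $(u\psi,A+\alpha)$ changes the energy by
\begin{equation}\label{LM}
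\int\frac{\rho^2}2|\nab_\alpha\psi|^2+\frac{\rho^4}{4\xi^2}(1-|\psi|^2)^2+\frac{(\curl\alpha)^2}{2\sigma}+H\curl\big((i\psi,\nab_\alpha\psi)+\alpha\big).
\end{equation}
This quantity is nonnegative.

Let $x,y$ be at distance $l\ge10\delta$, measured on the torus in case (i). The $l/5$-neighborhood of a shortest segment joining them is embedded, by our assumption on the torus. Rescaling a fixed map, we obtain $\psi$ of modulus one which equals $1$ outside this neighborhood. We may take $\psi=e^{-i\arg(\cdot-x)}$ on $B(x,l/10)$ and $\psi=e^{i\arg(\cdot-y)}$ on $B(y,l/10)$. We then let its modulus decrease linearly to zero in $B(x,\delta)$ and $B(y,\delta)$. If $l\le10\sigma^{-1/2}$ we take $\alpha=0$. Otherwise we take
$$\alpha=\big(1-\zeta(\sqrt\sigma(\cdot-x))-\zeta(\sqrt\sigma(\cdot-y))\big)\nab\arg\psi .$$
Since $\rho\le1$, the first three terms of \eqref{LM} contribute at most $2\pi\log(\min(l,\sigma^{-1/2})/\delta)+C$. The curl in the last term equals $2\delta^{-2}(\1_{B(y,\delta)}-\1_{B(x,\delta)})$, so that term is $2\pi(H(y)-H(x))+O(1)$. This proves \eqref{eosc} with $\delta$ in place of $\xi$. For $l<10\delta$ the same bound follows from the gradient estimate.

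If $\sigma>0$, then $H$ has mean zero, so
$$\|B-m\|_\infty\le\sigma\log(1+\sigma^{-1/2}/\delta)+C\sigma\le C|\log\delta| .$$
For small $\xi$ this forces $\delta=\xi$. All the assertions follow.
\end{proof}

\subsection{The cores}

A locally minimizing solution of $-\Delta U=U(1-|U|^2)$ in the plane is either a constant of modulus one or, up to translation and a constant phase, $u_0$ or $\bar u_0$ \cite{Sa,Sh,Mi}. We also recall that $f'(0)>0$, and that $1-f$ and $f'$ are $O(r^{-2})$ at infinity.

Since $\xi^2B\to0$, blow-ups of ground states at scale $\xi$ converge in $C^1_{\rm loc}$, up to gauge and extraction, to such a solution. Arguing by contradiction, we obtain the following uniform statements.
\begin{itemize}
\item[-] Each zero $a$ has degree $d_a=\pm1$. Up to gauge, $u(a+\xi\,\cdot)$ is $o(1)$-close in $C^1_{\rm loc}$ to $u_0$ or $\bar u_0$.
\item[-] The infimum $r_X$ of the distances between zeros satisfies $\xi/r_X=o(1)$.
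\item[-] For each $\eta>0$ there is $R$ such that, for small $\xi$, we have $\rho\ge1-\eta$ outside the discs $B(a,R\xi)$.
\end{itemize}

\begin{lem}
With $d(x)=\min(1,\dist(x,X))$, we have
\begin{equation}\label{decay}
|j|\le C\xi^{-1}(1+d/\xi)^{-3/4},\qquad1-\rho\le C(1+d/\xi)^{-3/2}.
\end{equation}
\end{lem}

\begin{proof}
We may assume $d=d(x)\ge R\xi$, with $R$ a large constant. On $B(x,d/2)$ the coefficient $\rho^{-2}$ is close to one. By Lemma \ref{osc}, the oscillation of $H$ there and $d^2\|B\|_\infty$ are at most $C\log(d/\xi)$. We apply the $W^{1,10}$ estimate for small perturbations of the Laplacian to \eqref{EL2}. It bounds the $L^{10}$ average of $\nab H$ on $B(x,d/4)$ by $Cd^{-1}\log(d/\xi)$. Since $|\nab\rho|\le C/\xi$, the gradient estimate on $B(x,\xi)$ then gives
$$|\nab H(x)|\le Cd^{-1}(d/\xi)^{1/5}\log(d/\xi).$$
This implies the first bound. The second follows from the maximum principle for the second equation of \eqref{EL2} on $B(x,d/2)$, where the boundary values contribute $O(e^{-cd/\xi})$.
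\end{proof}

\subsection{Separation of the vortices}

\begin{pro}\label{sep}
There is $r_0\in(0,1)$ such that, for small $\xi$, all the zeros of a ground state have degree $+1$ and $r_X\ge r_0$. Moreover $X$ has density $m/2\pi$.
\end{pro}

\begin{proof}
\emph{Step 1: smoothing.} Let $r=\min(r_X,r_*)$, where $r_*\le\hal$ is a small constant. The constants $C$ in this step and in \eqref{oscbar} do not depend on $r_*$. Let $\chi_r\ge0$ be a radial mollifier at scale $r$, supported in $B_{r/4}$. Set $\bar H=\chi_r*H$, $\bar B=\chi_r*B$ and $S=\|\bar B\|_\infty$.

Let $\vartheta$ be a smooth function with $\vartheta(t)=1/t$ for $t\ge\hal$, and let $F=(\vartheta(\rho^2)-1)j$. Then
$$-\Delta H+B=\sum_a\mu_a-\curl F .$$
Here $\mu_a$ is supported in $B(a,C\xi)$, is bounded by $C\xi^{-2}$, and has integral $2\pi d_a$. By \eqref{decay} we have $|F|\le C\xi^{-1}(1+d/\xi)^{-9/4}$. Hence, for every $x$,
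$$\int_{B(x,r/4)}|F|\le C\xi,\qquad\int_{B(x,r/4)}\frac{|F(y)|}{|x-y|}\,dy\le C .$$
Convolving the equation with $\chi_r$ gives
\begin{equation}\label{A}
-\Delta\bar H+\bar B=2\pi\sum_ad_a\chi_r(\cdot-a)+O(\xi r^{-3}).
\end{equation}
Next we convolve it with the function $\Gamma$, supported in $B_{r/4}$, for which $-\Delta\Gamma$ is the Dirac mass at $0$ minus $\chi_r$. This gives
$$H-\bar H=\sum_ad_a\log^+\frac r{\xi+|\cdot-a|}-\Gamma*B+O(1).$$
Since $B=\bar B+\sigma(H-\bar H)$, it follows that $\|\Gamma*B\|_\infty\le Cr^2S+C\sigma r^2(1+\|\Gamma*B\|_\infty)$. For small $r_*$ we conclude that
\begin{equation}\label{B}
H=\bar H+\sum_ad_a\log^+\frac r{\xi+|\cdot-a|}+O(1+r^2S).
\end{equation}

\emph{Step 2: blow-up at scale $r$.} Consider a sequence with $\xi\to0$ and $r^2S$ bounded. Choose a zero $a$ and let $K(y)=d_a(\bar H(a+ry)-\bar H(a))$. By \eqref{B} at $a$ and by \eqref{eosc},
\begin{equation}\label{low}
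d_a\big(H(a+ry)-\bar H(a)\big)\ge-\log(1+|y|)-C .
\end{equation}
After averaging, $K$ satisfies the same bound. Also $K(0)=0$, and $\Delta K$ is bounded by \eqref{A}. By Harnack's inequality, $K$ is locally bounded. Then \eqref{B} and \eqref{low} show that all the zeros $a+ry_i$ with $y_i$ bounded have degree $d_a$. Along a subsequence, $K$ converges to a solution of
$$-\Delta K=2\pi\sum_i\chi_1(\cdot-y_i)-d_a\lim r^2\bar B(a+r\,\cdot),\qquad K\ge-\log(1+|y|)-C .$$
Taking circular means, we see that if the right-hand side of this equation is nonnegative, its integral is at most $2\pi$.

If $r^2(1+S)\to0$, then $r=r_X$, and we may choose $a$ with another zero within distance $2r$. The integral is then at least $4\pi$, a contradiction. Therefore
\begin{equation}\label{rS}
r^2(1+S)\ge c,\qquad\text{and in particular}\qquad r\ge c|\log\xi|^{-1/2}.
\end{equation}

\emph{Step 3: the case $\sigma\le\xi$.} Here $B=m+o(1)$, so \eqref{rS} gives $r\ge c$. If $d_a=-1$, the right-hand side in Step 2 is bounded below by a positive constant. This is impossible.

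\emph{Step 4: the case $\sigma>\xi$.} Now $\bar H$ is periodic with mean zero. At a maximum point $x$ we have $\bar B(x)\ge m$. The error in \eqref{A} is $o(1)$, so there is a zero $a$ of degree $+1$ within $r/4$ of $x$. Harnack's inequality for $\bar H(x)-\bar H$ gives $\bar H(a)\ge\max\bar H-C(1+r^2S)$. With \eqref{B} at $a$ and \eqref{eosc}, we get
\begin{equation}\label{oscbar}
\max\bar H-\min H\le\log\frac1{r\sqrt\sigma}+C(1+r^2S).
\end{equation}
We multiply by $\sigma$ and take $r_*$ small to absorb the last term. This gives $S\le C\log(1/r)$. By \eqref{rS}, we deduce $r\ge c$ and $S\le C$. The right-hand side of \eqref{oscbar} is then at most $\hal|\log\xi|+C$. At a zero of degree $-1$, \eqref{B} would give $\bar H-H\ge|\log\xi|-C$. So there is no such zero.

Finally, $\curl v=\nu-B$ and $v$ is uniformly locally integrable. This gives the density of $X$.
\end{proof}

\section{The energy splitting}\label{s4}

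Let $r_1=r_0/10$. Given two triples $(\rho,v,H)$ and $(\tilde\rho,\tilde v,\tilde H)$, we write
$$s=v-\tilde v,\qquad t=H-\tilde H,\qquad n=\rho^2-\tilde\rho^2,\qquad\eta=\rho/\tilde\rho,$$
$$q=\frac12\rho^2|s|^2+\frac\sigma2t^2+\frac12\tilde\rho^2|\nab\eta|^2+\frac{n^2}{4\xi^2}.$$
When $\sigma=0$ we set $t=0$.

\subsection{Comparison of two cores}

The difference of two ground states with a common zero cannot concentrate in the core. Since $s$ need not be square integrable near the zero, we correct it by a gradient.

\begin{lem}\label{core}
Let two ground states with the same parameters vanish at $a$, and let $Q_a=\int_{B(a,r_1)}q$. There is a function $\phi_a\in W^{1,1}$, supported in $\overline{B(a,\xi)}$ and defined in a translation covariant way, such that $|s-\nab\phi_a|\le C/\xi$ on $B(a,r_1)$. For each fixed $R$,
$$\int_{B(a,R\xi)}|s-\nab\phi_a|^2+|n||\tilde v||s|\le o(1)Q_a .$$
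\end{lem}

\begin{proof}
\emph{Step 1: linearization.} We may assume $Q_a>0$. We argue along a sequence $\xi\to0$, in the variable $y=(x-a)/\xi$. On the disc of radius $\xi^{-1/4}$, we write each connection as $\np$ of a function vanishing on the boundary. Both connections tend to zero uniformly. Their difference $\alpha$ has curl $\xi^2\sigma t$, whose $L^2(dy)$ norm is at most $C\xi\sqrt{Q_a}$. Hence
\begin{equation}\label{alpha}
\|\alpha\|_{H^1}=o(\sqrt{Q_a}).
\end{equation}
Up to constant phases, the order parameters $U,\tilde U$ tend to $u_0$ in $C^1_{\rm loc}$. Both vanish at $0$, so $U/\tilde U=\eta e^{i\phi}\to1$ locally uniformly. We adjust the phase of $U$ so that $\int_{B_1}\phi=0$. In these variables, $s=\nab\phi-\alpha$.

Let $z$ be bounded and smooth away from $0$, and let $\bar z$ be its mean over a fixed disc in $B_R$. The inequalities of Hardy and Poincar\'e give
$$\|z-\bar z\|_{L^2(B_R)}\le C_R\||y|\nab z\|_{L^2(B_R)} .$$
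We apply this to $\phi$ and to $\eta-1$, whose mean is controlled by the term $n^2$ in $q$. It follows that $(U-\tilde U)/\sqrt{Q_a}$ is bounded in $L^2_{\rm loc}$. Subtracting the two equations and using \eqref{alpha}, we see that it is bounded in $W^{2,4}_{\rm loc}$. A subsequence converges in $C^1_{\rm loc}$ to a solution of
\begin{equation}\label{lin}
-\Delta Z-(1-f^2)Z+2(u_0,Z)u_0=0,\qquad Z(0)=0 .
\end{equation}
Write $Z=u_0z$. Then $z$ is locally bounded, $\int_{B_1}\operatorname{Im}z=0$, and by lower semicontinuity
\begin{equation}\label{fin}
\int_{\mc}f^2|\nab z|^2+f^4(\operatorname{Re}z)^2<\infty .
\end{equation}

\emph{Step 2: $Z=0$.} We use the theorem of del Pino, Felmer and Kowalczyk \cite{DFK}. It concerns the form
$$\int|\nab Z|^2-(1-f^2)|Z|^2+2(u_0,Z)^2$$
on the space where all three terms are integrable. This form is nonnegative, and vanishes only on the real span of $\partial_1u_0$ and $\partial_2u_0$.

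Let $z_0(r)$ be the angular mean of $z$. By rotation invariance, $u_0z_0$ and $Z'=u_0(z-z_0)$ both solve \eqref{lin}. By \eqref{fin} and Wirtinger's inequality, $\int|Z'|^2/|y|^2<\infty$. Hence $Z'$ belongs to the above space. Testing \eqref{lin} with $\zeta(\cdot/R)^2Z'$ and letting $R\to\infty$ shows that the form vanishes at $Z'$. Since $Z'(0)=0$ and $\nab u_0(0)$ is invertible, $Z'=0$.

The radial part satisfies $\dv(f^2\nab z_0)=2f^4\operatorname{Re}z_0$. Its imaginary part is therefore constant, hence zero. Testing with $\zeta(\cdot/R)^2\operatorname{Re}z_0$ and using \eqref{fin} shows that its real part is zero too.

\emph{Step 3: conclusion.} We have shown that $\|U-\tilde U\|_{C^1(B_R)}=o(\sqrt{Q_a})$. It follows that
$$|\eta-1|+|\phi|+|y||\nab\phi|=o(\sqrt{Q_a})\quad\text{on }B_R .$$
Take $\phi_a=\zeta\phi$, so that $s-\nab\phi_a=\nab((1-\zeta)\phi)-\alpha$. The estimates now follow from \eqref{alpha}, $|n|\le C|y|^2|\eta-1|$ and $|\tilde v|\le C_R/|y|$.
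\end{proof}

\subsection{The splitting formula}

Let $(u,A)$ be a stationary ground state, meaning that its gauge invariant quantities are stationary. By Proposition \ref{sep}, $X$ is a point configuration. A \emph{comparison triple} is a jointly stationary triple $(\tilde\rho,\tilde v,\tilde H)$, smooth outside $X$, with the following properties.
\begin{itemize}
\item[-] On each $B(a,r_1)$, $a\in X$, it is the triple of a copy, vanishing at $a$, of a minimizer on $\mc/\Lambda$.
\item[-] Elsewhere it is bounded with its derivatives, and satisfies $\tilde\rho\ge\hal$ and $|\tilde v|\le C\xi^{-1/4}$.
\end{itemize}
We define its energy density and its residuals by
$$\tilde e=\hal|\nab\tilde\rho|^2+\hal\tilde\rho^2|\tilde v|^2+\frac\sigma2\tilde H^2+\frac{(1-\tilde\rho^2)^2}{4\xi^2},\qquad g=\nu-m-\curl\tilde v-\sigma\tilde H,$$
$$\R_1=\tilde\rho^2\tilde v+\np\tilde H,\qquad\R_2=-\frac{\Delta\tilde\rho}{\tilde\rho}+|\tilde v|^2-\frac{1-\tilde\rho^2}{\xi^2}.$$
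The three residuals vanish on the discs $B(a,r_1)$.

\begin{lem}\label{split}
Let $Q=\la q\ra$ and $s'=s-\sum_a\nab\phi_a$. Then
\begin{equation}\label{esplit}
\la e\ra=\la\tilde e+\tilde Hg\ra+\la\R_1\cdot s+\hal\R_2n\ra+(1+o(1))Q .
\end{equation}
Moreover $s'$ is bounded, and
\begin{equation}\label{sprime}
\curl s'+\sigma t=g,\qquad\hal\la|s'|^2+\sigma t^2\ra\le(1+o(1))Q .
\end{equation}
\end{lem}

\begin{proof}
We have the identity
$$|\nab\rho|^2=|\nab\tilde\rho|^2+\tilde\rho^2|\nab\eta|^2-n\frac{\Delta\tilde\rho}{\tilde\rho}+\dv\Big(n\frac{\nab\tilde\rho}{\tilde\rho}\Big).$$
The field in the divergence tends to zero on $X$. Expanding the other terms of $e$ gives
$$\la e\ra=\la\tilde e+\tilde\rho^2\tilde v\cdot s+\sigma\tilde Ht+\hal\R_2n+n\,\tilde v\cdot s+q\ra .$$
Since $\curl s+\sigma t=g$, we have $\la\tilde\rho^2\tilde v\cdot s+\sigma\tilde Ht\ra=\la\R_1\cdot s+\tilde Hg\ra$.

Outside the discs $B(a,R\xi)$, \eqref{decay} gives, for small $\xi$,
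$$|n\,\tilde v\cdot s|\le C\xi|\tilde v|q\le CR^{-3/4}q,\qquad|s'|^2\le(1+CR^{-3/2})\rho^2|s|^2 .$$
Inside these discs we use Lemma \ref{core}. We conclude by letting $\xi\to0$, and then $R\to\infty$.
\end{proof}

\subsection{The Abrikosov solution}

\begin{proof}[Proof of item 1 of Theorem \ref{th1}]
Minimizers on $\mc/\Lambda$ are ground states. By Proposition \ref{sep} they have one zero, of degree one, which we place at the origin. Given two such minimizers, we use one as a comparison triple for the other. The residuals vanish and the energies are equal, so \eqref{esplit} gives $Q=0$. The two minimizers have the same $\rho$ and $v$, and are therefore gauge equivalent. The rotation invariance follows from uniqueness.
\end{proof}

Let $(\rho_\tr,v_\tr,H_\tr)$ be the triple of this solution. We call a function \emph{symmetric} if it is $\Lambda$-periodic and invariant under the rotation by $\pi/3$.

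\begin{lem}\label{ref}
There are symmetric functions $\psi_1,\psi_2$ such that
$$H_\tr=H_\Lambda-\Delta\psi_1,\qquad v_\tr=-\np H_\Lambda+\sigma\np\psi_1+\nab\psi_2 .$$
For every $k$, we have $\psi_1,\psi_2=o(1)$ and $1-\rho_\tr=O(\xi^2)$ in $C^k_{\rm loc}(\mc\setminus\Lambda)$.
\end{lem}

\begin{proof}
The first relation defines $\psi_1$, with mean zero. The field $v_\tr+\np H_\Lambda-\sigma\np\psi_1$ is curl-free, and its mean is zero by symmetry. This defines $\psi_2$, also with mean zero.

The field $F=(1-\rho_\tr^2)v_\tr$ tends to zero in $L^{3/2}$ of the torus. This follows from \eqref{decay} and from $|v_\tr|\le C/|x|$ in the core. Moreover
$$(-\Delta+\sigma)(H_\tr-H_\Lambda)=-\curl F,\qquad v_\tr+\np H_\Lambda=F-\np(H_\tr-H_\Lambda).$$
Hence $H_\tr-H_\Lambda$, $\psi_1$ and $\psi_2$ tend to zero in $W^{1,3/2}$.

It remains to bound the derivatives away from $\Lambda$. By \eqref{EL2}, $z=1-\rho_\tr$ solves
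$$-\xi^2\Delta z+2z=3z^2-z^3+\xi^2\rho_\tr^{-3}|\nab H_\tr|^2 .$$
By \eqref{decay}, $z$ and the right-hand side are locally $O(\xi^{3/2})$. So $\nab z=O(\xi^{1/2})$.

Suppose that $\rho_\tr$ is bounded in $C^{k,1/2}_{\rm loc}$, which we now know for $k=0$. Schauder estimates bound $H_\tr$ in $C^{k+1,1/2}_{\rm loc}$. The inverse of $-\xi^2\Delta+2$ is bounded on H\"older spaces, and its kernel decays exponentially at scale $\xi$. Using $\|z^2\|_{C^{k,1/2}}\le C\|z\|_\infty\|z\|_{C^{k,1/2}}$, we get first $z=O(\xi^{3/2})$ and then $z=O(\xi^2)$ in $C^{k,1/2}_{\rm loc}$. The equation then bounds $\Delta z$ in that space, so $\rho_\tr$ is bounded in $C^{k+2,1/2}_{\rm loc}$. Induction and interpolation complete the proof.
\end{proof}

\section{Exact crystallization: proof of Theorem \ref{th1}}\label{s5}

\begin{pro}\label{main}
For small $\xi$, every stationary ground state satisfies $\la e\ra\ge e_\tr+c\D$. If $\la e\ra=e_\tr$, it is almost surely gauge equivalent to a copy of the Abrikosov solution.
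\end{pro}

\begin{proof}
\emph{Step 1: the comparison triple.} Choose $\chi\in C_c^\infty(B_{3/4})$, invariant under the rotation by $\pi/3$, such that $\sum_{\gamma\in\Lambda}\chi(\cdot-\gamma)=1$. Then $\chi=1$ on $B_{1/4}$. If $a$ is regular, let $6\vartheta_a$ be the argument of $\sum_b(b-a)^6$, the sum being over its neighbors. Otherwise let $\vartheta_a=0$. For a symmetric function $\psi$, we define
$$T\psi(x)=\sum_{a\in X}(\chi\psi)\big(e^{-i\vartheta_a}(x-a)\big)\prod_{b\in X\setminus\{a\}}\Big(1-\zeta\Big(\frac{x-b}{2r_1}\Big)\Big).$$
This depends on $\vartheta_a$ only modulo $\pi/3$, and has three properties.
\begin{itemize}
\item[-] On $B(a,r_1)$, we have $T\psi=\psi(e^{-i\vartheta_a}(\cdot-a))$.
\item[-] If $X$ is a copy of $\Lambda$, then $T\psi$ is the corresponding copy of $\psi$.
\item[-] $T\psi$ vanishes at distance more than $3/4$ from $X$.
\end{itemize}
We set $\Phi=TH_\Lambda$ and
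$$\tilde\rho=1-T(1-\rho_\tr),\qquad\tilde H=\Phi-\Delta T\psi_1,\qquad\tilde v=-\np\Phi+\sigma\np T\psi_1+\nab T\psi_2 .$$
By Lemma \ref{ref} and the separation of $X$, this is a comparison triple. Its residual $g$ equals $\nu-m-(-\Delta+\sigma)\Phi$, which is the function appearing in \eqref{dual}.

\emph{Step 2: its energy and residuals.} Let
$$\Psi=\la\tilde e+\tilde Hg\ra-e_\tr,\qquad\Psi_0=W_\sigma(-\np\Phi,\Phi)+\la\Phi g\ra-W_\sigma^\tr .$$
We claim that
\begin{equation}\label{claim}
|\Psi_0|\le C\D,\qquad|\Psi-\Psi_0|\le o(1)\D,\qquad\la|\R_1|^2+\xi^2\R_2^2\ra\le o(1)\D .
\end{equation}
Both $\Psi$ and $\Psi_0$ vanish when $X=\Lambda$. We split their integrands using the cutoffs $\zeta((x-a)/r_1)$. By the first property of $T$, each core contributes exactly the same amount as in the lattice. (For $\Psi_0$, this contribution includes the renormalization.) So the cores drop out.

The remaining integrands are supported where $r_1/2\le\dist(x,X)\le3/4$. There they are smooth functions of $x$ and of a bounded number of positions and angles. For $\Psi_0$, this function is bounded in $C^2$. For $\Psi-\Psi_0$, it is $o(1)$ in $C^2$ by Lemma \ref{ref}. Indeed, each of its terms contains a factor $T\psi_1$, $T\psi_2$ or $\xi^{-1}T(1-\rho_\tr)$, or a derivative of one of these, and the other factors are bounded.

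We distribute each integrand among the points of $X$ with the weights
$$\zeta\big(\tfrac{x-a}2\big)\Big/\sum_{b\in X}\zeta\big(\tfrac{x-b}2\big),$$
and integrate in $x$. The resulting quantity $F(a)$ satisfies the hypotheses of Lemma \ref{null} with $L=3$. We have $M=C$ for $\Psi_0$, and $M=o(1)$ for $\Psi-\Psi_0$. Also $|F(a)|\le CM$ at every point. Lemma \ref{null} and \eqref{bad} give the first two bounds in \eqref{claim}.

In the same way, $\R_1$ and $\xi\R_2$ are $o(1)$ in $C^1$ as functions of the positions and angles, and they vanish for the lattice. By \eqref{chart}, they are at most $o(1)D_3(a)^{1/2}$ on $B(a,1)$ when $a$ is $3$-good. They are $o(1)$ near the other points, and vanish at distance more than $3/4$ from $X$. The third bound follows from \eqref{bad}.

\emph{Step 3: conclusion.} By \eqref{esplit}, \eqref{claim} and the Cauchy-Schwarz inequality,
\begin{equation}\label{almost}
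\la e\ra-e_\tr=\Psi_0+Q+o(1)(\D+Q).
\end{equation}
By \eqref{sprime}, the pair $(w,k)=(-\np\Phi+s',\Phi+t)$ satisfies \eqref{adm}. Proposition \ref{london}, together with \eqref{dual} and \eqref{sprime}, gives
$$\Psi_0+(1+o(1))Q\ge c\D .$$
On the other hand, \eqref{claim} gives $\Psi_0+Q\ge Q-C\D$. Adding a small multiple of this inequality to the previous one, we obtain $\Psi_0+Q\ge c(\D+Q)$. So for small $\xi$, \eqref{almost} yields
$$\la e\ra-e_\tr\ge c(\D+Q).$$
Suppose that $\la e\ra=e_\tr$. Then $\D=0$, so by \eqref{chart} $X$ is almost surely a copy of $\Lambda$. The comparison triple is then the corresponding copy of the Abrikosov solution. Since $Q=0$, we have $\rho=\tilde\rho$ and $v=\tilde v$.
\end{proof}

\begin{proof}[Proof of item 2 of Theorem \ref{th1}]
Every lattice has a nearly square sublattice. So $\T$ has a finite cover $\T'$ as in Definition \ref{gs}(i). Proposition \ref{main}, applied to a randomly shifted minimizer on $\T'$, shows that the minimal energy there is at least $e_\tr|\T'|$. Lifting $(u,A)$ to $\T'$ gives the inequality. In case of equality the lift is a minimizer, and Proposition \ref{main} identifies it. The converse is clear.
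\end{proof}

\section{Bounded domains: proof of Theorem \ref{th2}}\label{s6}

\subsection{The case $b>0$}

Here $\ell^{-2}\sim\he/m$, and $|\om\setminus\omega_{N_0}|\to0$ by \cite[Proposition A.1]{SS}. We may therefore take $x$ uniform in $\om$.

When $\he$ is of order $\ep^{-2}$, solutions satisfy $|u_\ep|\le1$ and $|\nab_{A_\ep}u_\ep|\le C/\ep$ up to the boundary \cite{FH}. The field $h=\curl A_\ep$ satisfies $-\np h=j(u_\ep,A_\ep)$, and $h=\he$ on $\partial\om$. So $\ell(h-\he)$ is uniformly Lipschitz, and $\ell^2h\to m$ uniformly.

Consider blow-ups at scale $\ell$ whose centers are at distance $\gg\ell$ from $\partial\om$. By interior estimates they are compact in $C^1_{\rm loc}$, up to gauge. Their limits are ground states of type (ii), with $\xi^2=b/m$. Along a subsequence, the laws of the blown-up quantities $(|u|,j,|\nab_Au|)$ therefore converge to the law of a stationary ground state.

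We compare a ground state of type (ii) in $B_R$ with the Abrikosov solution written in the same gauge, interpolating in an annulus of width one. This gives $\int_{B_R}e\le e_\tr|B_R|+C_bR$. Hence $\la e\ra\le e_\tr$. Proposition \ref{main} now gives item 1, and $\la e\ra=e_\tr$.

The blown-up kinetic and potential energy densities are uniformly bounded. So item 3 follows once we show that $\ell(h-\he)\to0$ uniformly. By \eqref{eosc} and compactness, the average of $\ell\nab h$ over a disc of radius $R\ell$ is at most $C_b(\log R)/R+o(1)$. This holds locally uniformly in $\om$, for each $R\ge2$. Thus $\ell\nab h$ tends weakly to zero, and Ascoli's theorem concludes the proof.

\subsection{The case $b=0$: upper bound without convexity}

Let $N\in\{\lfloor N_0\rfloor,\lceil N_0\rceil\}$. We take $(m/\bar h_N)^{1/2}$ as the unit of length. Let $\omega$, $\om'$ and $\xi$ denote $\omega_N$, $\om$ and $\ep$ in this unit, so that $m|\omega|=2\pi N$. We tile the plane by the Voronoi cells of $\Lambda$.

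The following facts come from \cite[Lemma 5.5, Propositions 5.6 and A.1]{SS}, which do not use convexity.
\begin{itemize}
\item[-] We have $N\to\infty$ and $\bar h_N/\he\to m_\lambda$.
\item[-] The diameter of $\omega$ is $O(\sqrt N)$, and $\dist(\omega,\partial\om')\to\infty$.
\item[-] The number $N_1$ of cells which meet $\partial\omega$ is $o(N)$.
\end{itemize}

\emph{Step 1: the vortices.} The $N_1$ boundary cells belong to a connected family $\mathcal S$ of $o(N)$ cells. To see this, add the cells along a grid of mesh $L$ covering $\omega$, and join each boundary cell to the grid. This uses $O(N/L+N_1L+\sqrt N)$ cells, and we let $L\to\infty$ slowly.

Choose a spanning tree of $\mathcal S$, and list its cells $K_1,K_2,\dots$ in depth-first order. Let
$$M_k=\frac m{2\pi}\sum_{i\le k}|K_i\cap\omega|,\qquad n_k=\lfloor M_k\rfloor-\lfloor M_{k-1}\rfloor\in\{0,1\}.$$
We put a vortex at the center of $K_k$ when $n_k=1$. We also put one at the center of every cell contained in $\omega$ and not in $\mathcal S$. The last $M_k$ is an integer, so there are exactly $N$ vortices. They all lie within distance one of $\omega$. Let $\nu$ be $2\pi$ times their counting measure.

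\emph{Step 2: the current.} The descendants of a cell form an interval in depth-first order. So each subtree has charge at most $2\pi$ in absolute value for the measure $\nu-m\1_\omega$, and the whole tree is neutral.

In each cell we solve $-\Delta\Phi=\nu-m\1_\omega$ with Neumann data. On a side crossed by the tree the data are constant, and the flux of $-\nab\Phi$ out of the subtree equals its charge. On all other sides the data are zero. Then $J=-\np\Phi$ satisfies $\curl J=\nu-m\1_\omega$ in the plane.

In a cell outside $\mathcal S$, the field $J$ is either $0$ or, by reflection symmetry, $j_0$. In a cell of $\mathcal S$, its renormalized energy is $O(1)$. Near each vortex $a$, the field $J-\np\log|x-a|$ is uniformly bounded. The total renormalized energy is therefore $\frac{2\pi}mNW_0^\tr+o(N)$.

\emph{Step 3: the energy.} Let $\rho=f(|x-a|/\xi)/f(M)$ in the discs $B(a,M\xi)$, and $\rho=1$ elsewhere. Choose $A$ whose magnetic field, in the original units, is $h_N$. We can then choose $u=\rho e^{i\varphi}$ with $\nab\varphi-A=J-\np h_N$. Expanding the energy gives
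$$G_\ep(u,A)\le\hal\|h_N-\he\|^2_{H^1(\om)}+N\Big(\pi\log\frac1\xi+\gamma_0+\frac{2\pi}mW_0^\tr+o_M(1)+o(1)\Big)-\int_{\om'}\rho^2J\cdot\np h_N,$$
where $o_M(1)\to0$ as $M\to\infty$. The last term, with its sign, equals
$$2\pi\sum_a\big(h_N(a)-\bar h_N\big)+\int(1-\rho^2)J\cdot\np h_N .$$
In our unit, $h_N-\bar h_N$ is nonnegative, vanishes on $\omega$, and has bounded Laplacian. By Harnack's inequality, it is bounded together with its gradient within distance $2$ of $\omega$. Only $o(N)$ vortices lie outside $\omega$, so the expression above is $o(N)+O(NM\xi)$.

Finally, $\pi\log(1/\xi)=\pi|\log\ep'|+\frac\pi2\log(m/m_\lambda)+o(1)$. Letting $\ep\to0$ and then $M\to\infty$ gives the upper bound in item 2.

\subsection{The case $b=0$: lower bound and identification of the limit}

Let $W$ be the renormalized energy of \cite{SS} relative to squares. We use item 1 of \cite[Theorem 5]{SS}, which applies to minimizers thanks to the upper bound. Its proof does not use convexity, as noted at the beginning of \cite[Section 7]{SS}. It uses the hypothesis on $h_0$ only when $\lambda=\lambda_\om$.

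The sets $\omega_N$ and $\omega_{N_0}$ are nested and have equivalent areas. After rescaling, that result therefore says the following. Along a subsequence, $P_\ep$ converges to a translation invariant law $P$, carried by fields with $\dv j=0$ and $\curl j=\nu-m$. Moreover
$$\min G_\ep\ge\min_{N\in\{\lfloor N_0\rfloor,\lceil N_0\rceil\}}G_\ep^N+N_0\Big(\frac{2\pi}m\int W\,dP+\frac\pi2\log\frac m{m_\lambda}+\gamma_0+o(1)\Big).$$
Comparing with the upper bound, we get $\int W\,dP\le W_0^\tr$.

By \cite[Corollary 4.5]{SS}, $P$ is the limit of the laws of randomly shifted periodic fields whose mean energies are at most $\int W\,dP+o(1)$. Replacing such a field by the divergence-free periodic field of mean zero with the same curl does not increase its energy. Proposition \ref{london} then shows that $\int W\,dP=W_0^\tr$, which proves item 2. It also shows that $\D\to0$ for these periodic configurations.

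For these configurations, let $a$ be the point whose Voronoi cell contains the origin. It is irregular with probability at most $C\D$, and regular cells have bounded area. So by \eqref{bad}, $D_L(a)\to0$ in probability for each $L$. By \eqref{chart}, the vortices of $P$-almost every $j$ form a copy of $\Lambda$.

The difference between $j$ and the corresponding copy of $j_0$ is then harmonic. Since $W(j)<\infty$, \cite[Lemma 4.7]{SS} gives $\int_{B_R}|j|=O(R^2\log R)$. So this difference is a constant vector $\mathbf c$, and $W(j)=W_0^\tr+\hal|\mathbf c|^2$. Since $\int W\,dP=W_0^\tr$, we have $\mathbf c=0$ almost surely. This proves item 1, and completes the proof of Theorem \ref{th2}. \qed

\begin{thebibliography}{99}

\bibitem{Ab} A. A. Abrikosov, On the magnetic properties of superconductors of the second group, \emph{Soviet Phys. JETP} 5 (1957), 1174--1182.

\bibitem{BBH} F. Bethuel, H. Brezis, F. H\'elein, \emph{Ginzburg-Landau Vortices}, Birkh\"auser, 1994.

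\bibitem{Ch} Q. Cheng, The Abrikosov ratio in the lowest Landau level: sharp values, rigidity, and stability, arXiv:2612.12459.

\bibitem{DFK} M. del Pino, P. Felmer, M. Kowalczyk, Minimality and nondegeneracy of degree-one Ginzburg-Landau vortex as a Hardy's type inequality, \emph{Int. Math. Res. Not.} (2004), 1511--1527.

\bibitem{DS} G. Di Fratta, V. V. Slastikov, The triangular Abrikosov constant and the Thomas-Fermi $\Gamma$-limit of rotating Bose-Einstein condensates, arXiv:2611.17543.

\bibitem{FP} M. Faulhuber, P. Petersen, Uniqueness of the hexagonal lattice's universal optimality, arXiv:2611.06278.

\bibitem{FT} L. Fejes T\'oth, \emph{Lagerungen in der Ebene, auf der Kugel und im Raum}, Springer, 1953.

\bibitem{FH} S. Fournais, B. Helffer, Optimal uniform elliptic estimates for the Ginzburg-Landau system, \emph{Contemp. Math.} 447 (2007); arXiv:math/0612242.

\bibitem{KRA} W. H. Kleiner, L. M. Roth, S. H. Autler, Bulk solution of Ginzburg-Landau equations for type II superconductors: upper critical field region, \emph{Phys. Rev.} 133 (1964), A1226--A1227.

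\bibitem{LM} L. Lassoued, P. Mironescu, Ginzburg-Landau type energy with discontinuous constraint, \emph{J. Anal. Math.} 77 (1999), 1--26.

\bibitem{Mi} P. Mironescu, Les minimiseurs locaux pour l'\'equation de Ginzburg-Landau sont \`a sym\'etrie radiale, \emph{C. R. Acad. Sci. Paris} 323 (1996), 593--598.

\bibitem{MS} C. B. Muratov, T. M. Simon, Rigidity of the Abrikosov lattice, arXiv:2612.10083.

\bibitem{O1} OpenAI, Universal optimality of the triangular lattice, preprint, September 2026, github.com/openai/math.

\bibitem{O2} OpenAI, An atomic certificate for triangular-lattice universal optimality, preprint, September 2026, github.com/openai/math.

\bibitem{O3} OpenAI, Triangular minimality for planar Coulomb renormalized energy, preprint, September 2026, github.com/openai/math.

\bibitem{PS} M. Petrache, S. Serfaty, Crystallization for Coulomb and Riesz interactions as a consequence of the Cohn-Kumar conjecture, \emph{Proc. Amer. Math. Soc.} 148 (2020), 3047--3057.

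\bibitem{RS} S. Rota Nodari, S. Serfaty, Renormalized energy equidistribution and local charge balance in 2D Coulomb systems, \emph{Int. Math. Res. Not.} (2015), 3035--3093.

\bibitem{Sa} E. Sandier, Locally minimising solutions of $-\Delta u=u(1-|u|^2)$ in $\mathbb R^2$, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 128 (1998), 349--358.

\bibitem{SS3} E. Sandier, S. Serfaty, The decrease of bulk-superconductivity close to the second critical field in the Ginzburg-Landau model, \emph{SIAM J. Math. Anal.} 34 (2003), 939--956.

\bibitem{SS} E. Sandier, S. Serfaty, From the Ginzburg-Landau model to vortex lattice problems, \emph{Comm. Math. Phys.} 313 (2012), 635--743. Numbering follows arXiv:1011.4617, version of January 2012.

\bibitem{Sh} I. Shafrir, Remarks on solutions of $-\Delta u=(1-|u|^2)u$ in $\mathbb R^2$, \emph{C. R. Acad. Sci. Paris} 318 (1994), 327--331.

\bibitem{ST} I. M. Sigal, T. Tzaneteas, Abrikosov vortex lattices at weak magnetic fields, \emph{J. Funct. Anal.} 263 (2012), 675--702.

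\bibitem{Th} F. Theil, A proof of crystallization in two dimensions, \emph{Comm. Math. Phys.} 262 (2006), 209--236.

\end{thebibliography}
\end{document}
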